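\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\dom}{\operatorname{dom}}

\title[The $\dbar$-Neumann problem with finitely smooth boundary]{Sharp Sobolev and H\"older estimates for the $\dbar$-Neumann problem on strictly pseudoconvex domains of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\C^n$ be a bounded strictly pseudoconvex domain with $C^{1,1}$ boundary, and let $1<p<\infty$. We prove that in every form degree 1) the Bergman projection is bounded on $L^p$; 2) Kohn's canonical solution operator maps $L^p$ to $H^{1/2,p}$ and $L^\infty$ to $C^{1/2}$; 3) the $\dbar$-Neumann operator maps $L^p$ to $H^{1,p}$. If the boundary is $C^r$ with $r\ge2$, the same gains hold at all Sobolev levels below $r-1+1/p$. The gains in 2) and 3) also hold at all H\"older levels below $r-1$. These thresholds cannot be raised.
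\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We establish the $L^p$ Sobolev and H\"older theory of the $\dbar$-Neumann problem on strictly pseudoconvex domains, with the optimal number of boundary derivatives.

Let $r=l+\kappa\ge2$, where $l$ is an integer and $0<\kappa\le1$. We call a bounded domain $D\subset\C^n$ \emph{strictly pseudoconvex of class $r$} if it has a $C^{l,\kappa}$ defining function $\rho$ on a neighborhood of $\ov D$ such that $\rho-c|z|^2$ is plurisubharmonic for some $c>0$. Class $2$ means $C^{1,1}$, and it includes every strictly pseudoconvex domain with $C^2$ boundary.

We use the Euclidean metric. On $(0,q)$-forms, $\Pc_q$ is the orthogonal projection onto $\ker\dbar$, $N_q$ is the $\dbar$-Neumann operator, and $S_q=\dbar^*N_q$ is Kohn's canonical solution operator. The adjoint $S_q^*$ extends $N_q\dbar$, and it equals $\dbar N_{q-1}$ if $q\ge2$.

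\begin{thm}\label{T1}
Let $D$ be strictly pseudoconvex of class $r\ge2$. Let $1\le q\le n$, $1<p<\infty$ and $s\ge0$. The following operators are bounded:
\begin{enumerate}
\item[(i)] $\Pc_{q-1}:H^{s,p}(D)\to H^{s,p}(D)$, if $s<r-1+\frac1p$;
\item[(ii)] $S_q,\,S_q^*:H^{s,p}(D)\to H^{s+\frac12,p}(D)$, if $s+\frac12<r-1+\frac1p$;
\item[(iii)] $N_q:H^{s,p}(D)\to H^{s+1,p}(D)$, if $s+1<r-1+\frac1p$.
\end{enumerate}
\end{thm}

\begin{thm}\label{T2}
Let $D$ be strictly pseudoconvex of class $r\ge2$. Let $1\le q\le n$ and $s>0$. The following operators are bounded:
\begin{enumerate}
\item[(i)] $S_q,\,S_q^*:L^\infty(D)\to C^{\frac12}(\ov D)$;
\item[(ii)] $S_q,\,S_q^*:\Lambda^s(\ov D)\to\Lambda^{s+\frac12}(\ov D)$, if $s+\frac12<r-1$;
\item[(iii)] $N_q:\Lambda^s(\ov D)\to\Lambda^{s+1}(\ov D)$, if $s+1<r-1$;
\item[(iv)] $\Pc_0:\Lambda^s(\ov D)\to\Lambda^s(\ov D)$, if $s<r-1$.
\end{enumerate}
\end{thm}

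The value $s=0$ is allowed in all parts of Theorem \ref{T1} already for $r=2$. So on a $C^{1,1}$ domain the Hodge decomposition holds in every $L^p$ and every degree, and the canonical operators gain as many derivatives as they do on the ball.

Our starting point is the work of Shi \cite{Shi22}, which refines that of Ligocka \cite{Lig84}. For $C^{k+3+\alpha}$ boundaries, Shi proved that $\Pc_0$ maps $C^{k+\beta}$ to $C^{k+\min\{\alpha,\beta/2\}}$, and that the Bergman kernel $B(\cdot,w)$ lies in $C^{k+\min\{\alpha,1/2\}}$. Both statements are contained in Theorem \ref{T2}(iv). Indeed, there is no loss of derivatives for $s<k+2+\alpha$, and $B(\cdot,w)$ is the projection of a test function.

For $C^\infty$ boundaries the subject is classical. Kohn \cite{Koh63} proved the $L^2$ Sobolev estimates. The $L^p$ and H\"older estimates are due to Greiner--Stein \cite{GS77} and Lieb--Range \cite{LR86} for Levi metrics, and to Beals--Greiner--Stanton \cite{BGS87} for general Hermitian metrics; see also Chang \cite{Cha89}. For $\Pc_0$ they are due to Phong--Stein \cite{PS77} and Ahern--Schneider \cite{AS79}. These proofs rest on parametrices or kernel expansions that use many derivatives of the boundary.

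Less is known for rough boundaries. The $L^2$ subelliptic estimate persists, even for piecewise smooth domains \cite{MS98}. Lanzani and Stein \cite{LS12} proved that $\Pc_0$ is bounded on $L^p$ for $C^2$ boundaries. Integral formulas give solutions of $\dbar$ that gain half a derivative, by the work of Henkin--Romanov \cite{HR71}, Gong \cite{Gon19} and Shi--Yao \cite{SY21}, but these are not the canonical solutions. We are not aware of an earlier proof, on $C^2$ domains, of the sharp gains for $S_q$ and $N_q$ with $p\ne2$, or of the $L^p$ boundedness of $\Pc_q$ for $1\le q\le n-2$.

Our proof uses neither a parametrix nor a kernel. It has three steps.

First, subtracting a Newtonian potential reduces the problem to harmonic forms. Their regularity is measured by the norms $\|\delta^{k-s}\nabla^k u\|_{L^p}$, where $\delta=-\rho$. The integer $k$ may be taken as large as we like, however rough the boundary is.

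Second, we show that the boundary condition survives differentiation. The derivatives of order $k$ of such a form differ by controlled errors from forms whose normal component vanishes \emph{throughout} $D$ (Lemma \ref{L:dec}). One error term is too rough to be estimated directly. It is coexact, and this is what allows us to reach the level $r-1$.

Third, on forms with identically vanishing normal component, the formal adjoint of $\dbar$ is unchanged, up to a scalar factor, if we insert a weight $\delta^a$ and pass to a complete metric of Bergman type. In that metric $\dbar+\dbar^*$ is uniformly elliptic. Its spectral gap grows like $\sqrt a$, and $a$ is about $2k$. For large $k$ the gap exceeds the rate of volume growth, and $L^2$ estimates imply $L^p$ estimates (Proposition \ref{P:tan}).

Several ingredients have a history. That the normal component solves a Dirichlet problem goes back to \cite{Koh63,GS77}. The spectral gap is that of Donnelly--Fefferman \cite{DF83} and Demailly \cite{Dem82}. Deriving decay from a gap is the method of Combes--Thomas \cite{CT73}; related weighted arguments for $\dbar$ appear in \cite{Chr91,BC00}. The coexact correction is analogous to Alinhac's good unknown \cite{Ali89}.

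The last theorem shows that the thresholds are the correct ones. We do not treat the endpoints themselves.

\begin{thm}\label{T3}
For every $n\ge2$ and $r\ge2$ there is a bounded strictly convex domain $D\subset\C^n$ with $C^r$ boundary that has the following property. For $1\le q\le n-1$, none of $\Pc_q$, $S_{q+1}$, $N_q$ maps $C^\infty(\ov D)$ into $H^{\sigma,p}(D)$ if $1<p<\infty$ and $\sigma>r-1+\frac1p$, or into $\Lambda^\sigma(\ov D)$ if $\sigma>r-1$.
\end{thm}

Section 2 treats weighted norms and the Dirichlet problem. Section 3 contains the estimates in the complete metric. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T3} in Section 5.

Here is our notation. The Bessel potential spaces $H^{s,p}$ and the H\"older--Zygmund spaces $\Lambda^s$ on $D$, as well as $C^\infty(\ov D)$, are defined by restriction from $\C^n$; see \cite{Tri83}. We write $\|\cdot\|_p$ for the norm of $L^p(D)$, and $1/p=0$ if $p=\infty$. The symbols $\pa_i$, $\pa^\alpha$ and $\nabla^k$ denote real partial derivatives, acting on the coefficients of a form. A form is harmonic if its coefficients are.

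\section{Preliminaries}

\subsection{Basic identities and smooth approximation}
We take the $d\ov z_J$ to be orthonormal, and let $\iota_j$ be the adjoint of $d\ov z_j\wedge$. For a function $\varphi$ put $\iota_\varphi=\sum\varphi_{z_j}\iota_j$. The formal adjoint of $\dbar$ is $\vt=-\sum\iota_j\,\pa/\pa z_j$, and $\Box=\dbar\vt+\vt\dbar=-\frac14\Delta$. We have
\begin{equation}\label{alg}
\vt(\varphi u)=\varphi\,\vt u-\iota_\varphi u,\qquad \vt\iota_\varphi=-\iota_\varphi\vt .
\end{equation}
A form in $C^1(\ov D)$ lies in $\dom\dbar^*$ if and only if $\iota_\rho u=0$ on $bD$. We call a form $T$ \emph{tangential} if $\iota_\rho T=0$ at every point of $D$. With $\delta=-\rho$, \eqref{alg} gives
\begin{equation}\label{tan}
T\text{ tangential}\quad\Longrightarrow\quad \vt T\text{ tangential},\quad \vt(\delta^aT)=\delta^a\vt T\quad(a\in\mathbb R).
\end{equation}

The following facts hold on bounded pseudoconvex domains \cite{CS01,Str10}. The $L^2$ norms of $S_q$ and $N_q$ are bounded in terms of the diameter. The form $S_qf$ is the solution of $\dbar v=\Pc_qf$ orthogonal to $\ker\dbar$. With $S_{n+1}=0$,
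\begin{equation}\label{NS}
\dbar S_q^*=0,\qquad \dbar^*S_q^*=I-\Pc_{q-1},\qquad N_q=S_q^*S_q+S_{q+1}S_{q+1}^* .
\end{equation}
On a smooth strictly pseudoconvex domain all these operators preserve $C^\infty(\ov D)$, by Kohn's theorem.

Let $\rho_\nu$ be the convolution of $\rho$ with a radial mollifier of radius $1/\nu$. Then $\rho_\nu$ decreases to $\rho$. For large $\nu$ the sets $D_\nu=\{\rho_\nu<0\}$ are smooth strictly pseudoconvex domains increasing to $D$. The $C^{l,\kappa}$ norm of $\rho_\nu$ is bounded uniformly in $\nu$. Its complex Hessian, and its gradient on $bD_\nu$, are uniformly bounded below.

\begin{lemma}\label{L:lim}
The operators $\Pc_q$, $S_q$, $S_q^*$ of $D_\nu$, extended by zero, converge to those of $D$ in the weak operator topology of $L^2(D)$.
\end{lemma}

\begin{proof}
The operators are uniformly bounded, and closed forms on $D$ restrict to closed forms on $D_\nu$. So a weak limit point $F$ of $\Pc_q^{(\nu)}f$ is closed, and $f-F$ is orthogonal to $\ker\dbar$. Thus $F=\Pc_qf$. A weak limit point of $S_q^{(\nu)}f$ then solves $\dbar v=\Pc_qf$ and is orthogonal to $\ker\dbar$, so it is $S_qf$. Weak convergence passes to adjoints.
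\end{proof}

\noindent\textbf{Convention.} Until the last step of Section 4, $D$ and $\rho$ stand for $D_\nu$ and $\rho_\nu$. Constants may depend on the exponents, but \emph{not on $\nu$}. We fix $1<p\le\infty$, a small $\ve\in(0,\frac18)$, and a non-integer $r'\in(r-\ve,r)$. Note that $r'>2-\ve$.

\subsection{Weighted norms}
Say that $\chi$ has \emph{order $\mu$} if $|\nabla^i\chi|\lesssim1+\delta^{\mu-i}$ for all $i\ge0$.

Let $\tau$ solve $\Delta\tau=1$ in $D$, with $\tau=0$ on $bD$. Since $\Delta\rho\approx1$, the maximum principle gives $-\tau\approx\delta$. By the Schauder estimates \cite[Ch.~6, 8]{GT01}, $\tau$ is bounded in $C^{r'}(\ov D)$. As $\tau-|z|^2/4n$ is harmonic, it follows that
\begin{equation}\label{tau}
\nabla^i\tau\text{ has order }r'-i\qquad(i\ge0).
\end{equation}
Both $|\nabla\tau|$ and $|\nabla\rho|$ are bounded below on a collar of $bD$ of fixed width. Choose cutoffs $\chi_0,\chi_1$, which are smooth functions of $\tau$ supported in this collar, with $\chi_1=1$ near $bD$ and $\chi_0=1$ near the support of $\chi_1$. Then $\chi_0/|\nabla\tau|^2$ has order $r'-1$.

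For $\sigma\in\mathbb R$ and an integer $k>\max\{\sigma,0\}$, put
\[
[v]_{\sigma,k}=\sum_{i\le k}\|\delta^{k-\sigma}\nabla^iv\|_p .
\]
We suppress $k$. An inequality $[v]_\sigma\lesssim[w]_{\sigma'}$ means that for each $k$ on the left it holds with some $k$ on the right. Clearly $[v]_\sigma\lesssim[v]_{\sigma'}$ for $\sigma\le\sigma'$, and $[\nabla v]_{\sigma-1}\lesssim[v]_\sigma$.

\begin{lemma}\label{L:norm}
Let $v\in C^\infty(\ov D)$.
\begin{enumerate}
\item[(a)] If $e>-1/p$, then $\|\delta^e\nabla^iv\|_p\lesssim[v]_{i-e}$.
\item[(b)] If $\chi$ has order $\mu$ and $\sigma<\mu+1/p$, then $[\chi v]_\sigma\lesssim[v]_{\max\{\sigma,\sigma-\mu\}}$.
\item[(c)] If $v$ is harmonic, the norms $[v]_{\sigma,k}$ for different $k$ are equivalent. For $\sigma<\sigma'$ and $\eta>0$,
\[
[v]_\sigma\le\eta[v]_{\sigma'}+C_\eta\|v\|_{L^1(D')},\qquad [v]_\sigma\lesssim\|\delta^{k-\sigma}\nabla^kv\|_p+\|v\|_{L^1(D')},
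\]
where $D'=\{\delta>c\}$ and $c>0$ depends on the parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), iterate Hardy's inequality $\|\delta^ev\|_p\lesssim\|\delta^{e+1}v\|_p+\|\delta^{e+1}\nabla v\|_p$, valid for $e>-1/p$.

For (b), the Leibniz rule produces the terms $\delta^{k-\sigma}(1+\delta^{\mu-j})|\nabla^iv|$ with $i+j\le k$. We have $k-\sigma+\mu-j\ge i+\mu-\sigma>-1/p$, so (a) applies.

For (c), the equivalence follows from Hardy's inequality and the Cauchy estimate $\|\delta^{e+1}\nabla v\|_p\lesssim\|\delta^ev\|_p$. Splitting $D$ into $D'$ and its complement gives the first inequality. For the second, the terms with $i<k$ are bounded by $[v]_{\sigma-1}$, and can be absorbed by the first.
\end{proof}

We shall use the following known fact on the limit domain. It is \cite[Theorem 4.2]{JK95} for $p<\infty$, and the Hardy--Littlewood lemma for $p=\infty$.

\begin{lemma}\label{L:JK}
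Let $v$ be harmonic on a bounded Lipschitz domain $D$, with $\delta$ comparable to the boundary distance. Then $\|v\|_{H^{\sigma,p}(D)}\lesssim[v]_\sigma$ for $1<p<\infty$ and $\sigma\ge0$. Also $\|v\|_{\Lambda^\sigma(\ov D)}\lesssim[v]_\sigma$ for $p=\infty$ and $\sigma>0$.
\end{lemma}

\subsection{The Dirichlet problem}
For $\beta$ on $\C^n$, let $\|\beta\|_{(\sigma)}$ be its norm in $H^{\sigma,p}(\C^n)$ if $p<\infty$, and in $\Lambda^\sigma(\C^n)$ if $p=\infty$. Let $H\beta$ be the harmonic function on $D$ with the same boundary values as $\beta$.

\begin{lemma}\label{L:dir}
Let $1/p<\sigma<r'+1/p$.
\begin{enumerate}
\item[(a)] If $\sigma-1/p\notin\mathbb Z$, and $\psi\in C^\infty(\ov D)$ vanishes on $bD$, then $[\psi]_\sigma\lesssim[\Delta\psi]_{\sigma-2}$.
\item[(b)] If $\beta\in C_c^\infty(\C^n)$, then $[H\beta]_\sigma\lesssim\|\beta\|_{(\sigma)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
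(a) Let $G$ be the positive Green operator of $D$. For $0<\gamma<1$ we have $-\Delta(-\tau)^\gamma\approx\delta^{\gamma-2}$, and hence $G\delta^{\gamma-2}\lesssim\delta^\gamma$. So $f\mapsto\delta^{-\sigma}G(\delta^{\sigma-2}f)$ is bounded on $L^\infty$ for $0<\sigma<1$. By symmetry it is bounded on $L^1$ for $1<\sigma<2$. Interpolation gives
\[
\|\delta^{-\sigma}\psi\|_p\lesssim\|\delta^{2-\sigma}\Delta\psi\|_p,\qquad 1/p<\sigma<1+1/p .
\]
Interior estimates on Whitney balls and Lemma \ref{L:norm}(a) prove (a) in this range.

Now let $\sigma>1+1/p$, and assume (a) at all admissible levels up to $\sigma-\frac12$. In particular $[\psi]_{\sigma-1+\ve}\lesssim[\Delta\psi]_{\sigma-2}$. Write $\tau_i=\pa_i\tau$ and $X_{jm}=\tau_j\pa_m-\tau_m\pa_j$. The function $X_{jm}\psi$ vanishes on $bD$. The difference $\Delta X_{jm}\psi-X_{jm}\Delta\psi$ is bilinear in $\nabla^2\tau$ and $\nabla^2\psi$. The induction hypothesis, \eqref{tau} and Lemma \ref{L:norm}(b) give
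\[
[X_{jm}\psi]_{\sigma-1}\lesssim[\Delta\psi]_{\sigma-2}+[\psi]_{\sigma-1+\ve}\lesssim[\Delta\psi]_{\sigma-2}.
\]
Put $Y_{jmi}=X_{jm}\pa_i\psi$. It differs from $\pa_iX_{jm}\psi$ by a term bilinear in $\nabla^2\tau$ and $\nabla\psi$. Since $\sigma-2<r'-2+1/p$, Lemma \ref{L:norm}(b) gives $[Y_{jmi}]_{\sigma-2}\lesssim[\Delta\psi]_{\sigma-2}$. Finally,
\[
|\nabla\tau|^2\pa_m\pa_i\psi=\sum_j\tau_jY_{jmi}+\tau_m\Big(\tau_i\Delta\psi-\sum_jY_{ijj}\Big).
\]
This bounds $[\chi_0\nabla^2\psi]_{\sigma-2}$. The remaining part of $[\psi]_\sigma$ is bounded by $[\psi]_{\sigma-1}$.

(b) Let $\beta=\sum_{j\ge0}\beta_j$ be the Littlewood--Paley decomposition. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put $\beta^\sharp=\sum\chi(2^j\tau)\beta_j$. Then $\beta^\sharp\in C^\infty(\ov D)$ and $\beta^\sharp=\beta$ on $bD$. By \eqref{tau}, $|\nabla^i\chi(2^j\tau)|\lesssim2^{ji}$. Only indices with $2^j\delta\lesssim1$ contribute, so for $k>\sigma$
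\[
\delta^{k-\sigma}\sum_{i\le k}|\nabla^i\beta^\sharp|\lesssim\sum_{i\le k}\sup_j2^{j(\sigma-i)}|\nabla^i\beta_j| .
\]
The right side has $L^p$ norm $\lesssim\|\beta\|_{(\sigma)}$. Applying (a) to $\beta^\sharp-H\beta$ proves (b) when $\sigma-1/p\notin\mathbb Z$. The other values follow by interpolation in $\sigma$, complex if $p<\infty$ and real if $p=\infty$.
\end{proof}

\section{Estimates in a complete metric}

Consider the complete Hermitian metric
\[
|\xi|_g^2=\delta^{-1}|\xi|^2+\delta^{-2}|\pa\rho(\xi)|^2 .
\]
On $(0,q)$-forms it induces the inner product
\begin{equation}\label{ip}
\langle u,v\rangle_g=\delta^q\Big(\langle u,v\rangle-\frac{\langle\iota_\rho u,\iota_\rho v\rangle}{\delta+|\pa\rho|^2}\Big).
\end{equation}
Thus $|u|_g\le\delta^{q/2}|u|$, and $\langle T,v\rangle_g=\delta^q\langle T,v\rangle$ if $T$ is tangential.

Let $g_z$ be the constant metric obtained by freezing $g$ at $z$. Let $B(z)$ be the $g_z$-ball about $z$ of small fixed radius $c_0$. The bound on $\nabla^2\rho$ gives
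\[
|\pa\rho_\zeta(\xi)-\pa\rho_{\zeta'}(\xi)|\lesssim|\zeta-\zeta'|\,|\xi|\le\delta(z)\,|\zeta-\zeta'|_{g_z}|\xi|_{g_z}.
\]
Hence $4B(z)\subset D$ if $c_0$ is small. Moreover, in linear coordinates in which $g_z$ is Euclidean, the matrix of $g$ and the function $\delta/\delta(z)$ are uniformly Lipschitz on $4B(z)$. They are close to the identity and to $1$, respectively. We call these \emph{normalized coordinates}. The Euclidean volume of $B(z)$ is $|B(z)|\approx\delta(z)^{n+1}$.

Choose a maximal set $\{z_i\}$ whose mutual $g$-distances $d_{ij}$ exceed a small constant. The balls $B_i=B(z_i)$ cover $D$, the balls $4B_i$ have bounded overlap, and
\begin{equation}\label{growth}
\#\{j:d_{ij}\le R\}\le Ce^{CR},\qquad \delta(z_i)/\delta(z_j)\le Ce^{Cd_{ij}} .
\end{equation}

For $p<\infty$ put $\ell=p$. For $p=\infty$ fix a finite $\ell\ge n/\ve$, so that $\ell>2n$. Define
\[
A_i(v)=\Big(\frac1{|B_i|}\int_{B_i}|v|^\ell\,dV\Big)^{1/\ell},\qquad
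\|v\|_X=\begin{cases}\|v\|_p,&p<\infty,\\ \sup_iA_i(v),&p=\infty.\end{cases}
\]
In both cases $\|v\|_X\le\|v\|_p$. If $p<\infty$, then $\|v\|_X^p\approx\sum|B_i|A_i(v)^p$.

For $a\ge2$ write $|v|_a=\delta^{a/2}|v|_g$. Let $\Hc$ be the Hilbert space of $(0,*)$-forms with $\int|v|_a^2\,dV<\infty$. Let $\dbar_a^*$ be the adjoint of the maximal extension of $\dbar$ in $\Hc$, and let $\Dc=\dbar+\dbar_a^*$. This operator is self-adjoint.

The K\"ahler metric $\omega=i\pa\dbar(-\log\delta)$ is uniformly equivalent to $g$, and the weight $\delta^a$ has curvature $a\omega$. We apply Demailly's theorem \cite{Dem82} to the $(n,q)$-forms $f\wedge dz_1\wedge\dots\wedge dz_n$. It says that each closed $(0,q)$-form $f\in\Hc$, $q\ge1$, equals $\dbar v$ for some $v$ with
\[
\int|v|_\omega^2\,\delta^a\,dV\le\frac1{qa}\int|f|_\omega^2\,\delta^a\,dV .
\]
Consequently $\ker\Dc$ consists of the holomorphic functions in $\Hc$. The rest of the spectrum lies outside $(-c\sqrt a,c\sqrt a)$, with $c$ \emph{independent of $a$}.

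Let $\Pi_0$ be the projection onto $\ker\Dc$. Let $K$ be the inverse of $\Dc$ on $(\ker\Dc)^\perp$, extended by zero. Then $\Pi=\Pi_0+\dbar K$ is the projection onto $\ker\dbar$. For $Y\in\dom\dbar$ and $T\in\dom\dbar_a^*$,
\begin{equation}\label{hodge}
Y=\Pi Y+K\dbar Y,\qquad \Pi T=\Pi_0T+K\dbar_a^*T .
\end{equation}

\begin{lemma}\label{L:hodge}
There is $a_0$ such that for $a\ge a_0$ and $v\in\Hc$,
\[
\big\||\Pi v|_a\big\|_X+\big\||Kv|_a\big\|_X\lesssim\big\||v|_a\big\|_X .
\]
If $p=\infty$, we also have
\[
\big\||\Pi_0v|_a\big\|_\infty+\big\||Kv|_a\big\|_\infty\lesssim\big\||v|_a\big\|_X,\qquad
\big\|\delta^{-\ve}|\Pi v|_a\big\|_X\lesssim\big\|\delta^{-\ve}|v|_a\big\|_X .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a bounded function that is $L$-Lipschitz for $g$. Then $e^\varphi\Dc e^{-\varphi}-\Dc$ is a bounded operator of norm at most $CL$, with $C$ independent of $a$. Take $L=c'\sqrt a$ with $c'$ small. A Neumann series bounds $e^\varphi(\Dc-\zeta)^{-1}e^{-\varphi}$ on the circle $|\zeta|=c\sqrt a/2$, uniformly in $\varphi$. On this circle,
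\[
\Pi_0=-\frac1{2\pi i}\oint(\Dc-\zeta)^{-1}d\zeta,\qquad K=\frac1{2\pi i}\oint(\Dc-\zeta)^{-1}\frac{d\zeta}\zeta .
\]
Taking for $\varphi$ truncations of $L$ times the distance to $z_j$, we obtain
\begin{equation}\label{decay}
\|1_{4B_i}\Pi_01_{B_j}\|_{\Hc\to\Hc}+\|1_{4B_i}K1_{B_j}\|_{\Hc\to\Hc}\le C_ae^{-c'\sqrt a\,d_{ij}} .
\end{equation}

Suppose first that $p\ge2$, so that $\ell\ge2$. Put
\[
M_i=\sum_je^{-c'\sqrt a\,d_{ij}}\big(|B_j|/|B_i|\big)^{1/2}A_j(|v|_a).
\]
By \eqref{decay}, the $L^2$ averages of $|\Pi_0v|_a$ and $|Kv|_a$ over $4B_i$ are $\lesssim M_i$. Since $\Pi_0v$ is a holomorphic function, $|\Pi_0v|_a\lesssim M_i$ on $2B_i$.

In normalized coordinates $\Dc$ is a uniformly elliptic first order system. Its leading coefficients are uniformly Lipschitz, and its other coefficients are bounded in terms of $a$. We therefore have the interior Calder\'on--Zygmund estimate
\[
\|w\|_{W^{1,\ell}(B_i)}\lesssim\|\Dc w\|_{L^\ell(2B_i)}+\|w\|_{L^2(2B_i)}
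\]
in these coordinates. Apply it to $w=\delta(z_i)^{a/2}Kv$, using $\Dc Kv=v-\Pi_0v$. This gives
\[
A_i(|Kv|_a)+A_i(|\dbar Kv|_a)\lesssim M_i .
\]
If $\ell>2n$, Sobolev's embedding also gives $\sup_{B_i}|Kv|_a\lesssim M_i$.

The constant $C$ in \eqref{growth} does not depend on $a$. For large $a$, Schur's test therefore yields all the asserted bounds, including the one with the extra weight $\delta^{-\ve}$. The case $p<2$ follows by duality, because $\Pi$ and $K$ are self-adjoint.
\end{proof}

The next proposition converts this into a statement about Euclidean norms.

\begin{prop}\label{P:tan}
Let $Y=T+E$, where $T$ and $E$ are $(0,q)$-forms in $C^\infty(\ov D)$, $Y$ is harmonic, and $T$ is tangential. If $q=0$, assume that $T=\vt T'$ with $T'\in C^\infty(\ov D)$ tangential. Let $\lambda\ge\lambda_0:=(a_0+n)/2$, and put
\[
M=\|\delta^{\lambda+1/2}\dbar Y\|_X+\|\delta^{\lambda+1/2}\vt T\|_X .
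\]
Then
\begin{align}
\|\delta^\lambda Y\|_X&\lesssim\|\delta^\lambda E\|_X+M,\label{A1}\\
\|\delta^\lambda Y\|_p&\lesssim\|\delta^{\lambda-\ve}E\|_X+M.\label{A2}
\end{align}
If $q=0$, then \eqref{A2} holds with $\delta^\lambda$ in place of $\delta^{\lambda-\ve}$.
\end{prop}

\begin{proof}
Take $a=2\lambda-q$. Let $Z$ be a smooth tangential $(0,m)$-form, and let $\phi$ be a test form of degree $m-1$. By \eqref{ip} and \eqref{tan},
\[
\int\langle Z,\dbar\phi\rangle_g\,\delta^a=\int\langle\delta^{a+m}Z,\dbar\phi\rangle=\int\delta^{a+m}\langle\vt Z,\phi\rangle=\int\langle\delta\,\vt Z,\phi\rangle_g\,\delta^a .
\]
Since $g$ is complete, test forms are dense in $\dom\dbar$. Hence $\dbar_a^*Z=\delta\,\vt Z$ whenever $Z$ and $\delta\,\vt Z$ belong to $\Hc$.

If $q\ge1$, it follows from \eqref{hodge} that $\Pi T=K(\delta\,\vt T)$. If $q=0$, then $T=\dbar_a^*(T'/\delta)$, so $\Pi T=0$. In both cases
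\begin{equation}\label{rep}
Y=\Pi E+KF,\qquad F=\dbar Y+\delta\,\vt T,\qquad \big\||F|_a\big\|_X\le M .
\end{equation}
Also $\delta^\lambda|T|=|T|_a$ and $|E|_a\le\delta^\lambda|E|$. Therefore
\[
\delta^\lambda|Y|\le|Y|_a+2\delta^\lambda|E|\le|\Pi E|_a+|KF|_a+2\delta^\lambda|E| .
\]
Lemma \ref{L:hodge} gives \eqref{A1}, and with it the whole proposition for $p<\infty$.

Let $p=\infty$. Each point $z$ is the center of a Euclidean ball $Q\subset B(z)$ of radius comparable to $\delta(z)$, and $|B(z)|/|Q|\approx\delta(z)^{1-n}$. So the mean of a function $|w|$ over $Q$ is at most a constant times
\[
\delta(z)^{-(n-1)/\ell}\Big(\frac1{|B(z)|}\int_{B(z)}|w|^\ell\Big)^{1/\ell}.
\]
Here $(n-1)/\ell\le\ve$. Use the mean value property of $Y$ on $Q$. Estimate $|\Pi E|_a$ and $\delta^\lambda|E|$ in the way just described, and estimate $|KF|_a$ in $L^\infty$. Lemma \ref{L:hodge} then gives \eqref{A2}. If $q=0$, then $\Pi E=\Pi_0E$, and the last assertion follows directly from \eqref{rep} and Lemma \ref{L:hodge}.
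\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Differentiating the boundary condition}
We first produce the tangential forms to which Proposition \ref{P:tan} will be applied. The reason for using $\tau$ is that $\Delta\tau$ is constant. Hence no third derivative of $\tau$ occurs in the Laplacian of $\iota_\tau U$.

\begin{lemma}\label{L:dec}
Let $U\in C^\infty(\ov D)$ be a harmonic $(0,q)$-form, $q\ge1$, with $\iota_\rho U=0$ on $bD$. Let $|\alpha|=k>r+2$. Then
\[
\pa^\alpha U=T+\Gamma-\vt\Sigma,
\]
where $T,\Gamma,\Sigma\in C^\infty(\ov D)$ and $T$ is tangential. For every $\sigma\ge0$ with $\sigma+\ve<r'-1+1/p$,
\begin{align}
\|\delta^{k-\sigma-1}\Gamma\|_p+\|\delta^{k-\sigma}\nabla\Gamma\|_p&\lesssim[U]_{\sigma+2\ve},\label{Gam}\\
\|\delta^{k-\sigma-\ve}\vt\Sigma\|_p&\lesssim[U]_{\sigma-1+2\ve}.\label{Sig}
\end{align}
\end{lemma}

\begin{proof}
The form $\psi=\iota_\tau U$ vanishes on $bD$, and $\Delta\psi=2\sum_i\iota_{\pa_i\tau}\pa_iU$. Apply Lemma \ref{L:dir}(a) at an admissible level in $[\sigma+1,\sigma+1+\ve]$, and then Lemma \ref{L:norm}(b) with $\mu=r'-2$. This gives
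\begin{equation}\label{psi}
[\psi]_{\sigma+1}\lesssim[U]_{\sigma+2\ve}.
\end{equation}
Define
\[
\theta=\chi_0\,\dbar\tau/|\pa\tau|^2,\qquad \Sigma=(\pa^\alpha\tau)\,\theta\wedge U,\qquad W=\pa^\alpha U+\vt\Sigma .
\]
The coefficients of $(\pa^\alpha\tau)\theta$ have order $r'-k<0$. By Lemma \ref{L:norm}(b),
\[
[\Sigma]_{\sigma+\ve+1-k}\lesssim[U]_{\sigma+\ve+1-r'}\lesssim[U]_{\sigma-1+2\ve}.
\]
This proves \eqref{Sig}, and also
\begin{equation}\label{W}
[W]_{\sigma+\ve-k}\lesssim[U]_{\sigma+\ve}.
\end{equation}

Where $\chi_0=1$ we have $\iota_\tau\Sigma=(\pa^\alpha\tau)(U-\theta\wedge\psi)$. So by \eqref{alg},
\[
\iota_\tau\vt\Sigma=\iota_{\pa^\alpha\tau}U-(\pa^\alpha\tau)\vt U+\vt\big((\pa^\alpha\tau)\theta\wedge\psi\big).
\]
The first term on the right cancels the term in the Leibniz expansion of $\iota_\tau\pa^\alpha U$ in which all derivatives fall on $\tau$. Hence, where $\chi_0=1$, the form $\iota_\tau W$ equals
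\begin{equation}\label{R}
R=\pa^\alpha\psi-\sum_{0<\gamma<\alpha}\binom\alpha\gamma\iota_{\pa^\gamma\tau}\pa^{\alpha-\gamma}U-(\pa^\alpha\tau)\vt U+\vt\big((\pa^\alpha\tau)\theta\wedge\psi\big).
\end{equation}
We claim that
\begin{equation}\label{Rest}
\|\delta^{k-\sigma-1}R\|_p+\|\delta^{k-\sigma}\nabla R\|_p\lesssim[U]_{\sigma+2\ve}.
\end{equation}

For the first term of \eqref{R}, this is \eqref{psi}. The second and third terms are bilinear in $\nabla^{j+1}\tau$ and $\nabla^{k-j}U$ with $1\le j\le k-1$. For such $j$ we have $\sigma+1-k<(r'-1-j)+1/p$. So Lemma \ref{L:norm}(b) gives
\[
[\nabla^{j+1}\tau\otimes\nabla^{k-j}U]_{\sigma+1-k}\lesssim[U]_{\max\{\sigma+1-j,\ \sigma+2-r'\}}\lesssim[U]_{\sigma+\ve}.
\]

For the last term, choose $e$ with
\[
\max\{-\sigma,-1/p\}<e<\min\{r'-1-\sigma,\ 1-1/p\}.
\]
By \eqref{tau}, its contribution to \eqref{Rest} is $\lesssim\sum_{i\le2}\|\delta^{e-1+i}\nabla^i\psi\|_p$. Since $\psi$ vanishes on $bD$ and $e<1-1/p$, Hardy's inequality gives $\|\delta^{e-1}\psi\|_p\lesssim\|\delta^e\nabla\psi\|_p$. By Lemma \ref{L:norm}(a), the sum is $\lesssim[\psi]_{1-e}\lesssim[\psi]_{\sigma+1}$. This proves \eqref{Rest}.

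On the collar, let $\pi_\rho$ and $\pi_\tau$ be the pointwise orthogonal projections onto $\ker\iota_\rho$ and $\ker\iota_\tau$. They agree on $bD$, and their gradients are $O(\delta^{-\ve})$. Therefore $|\pi_\tau-\pi_\rho|\lesssim\delta^{1-\ve}$. Put $T=\chi_1\pi_\rho W$ and
\[
\Gamma=W-T=(1-\chi_1)W+\chi_1(\pi_\tau-\pi_\rho)W+\chi_1\,\theta\wedge R .
\]
Now \eqref{Gam} follows from \eqref{W} and \eqref{Rest}.
\end{proof}

\subsection{The main estimate}
For a fixed large $k$, write $\{v\}_\sigma=\|\delta^{k-\sigma}\nabla^kv\|_X$.

\begin{prop}\label{P:main}
Let $0\le t<t'\le t+\frac12$ and $t'<r-1+1/p$. Take $\ve$ so small that $t+3\ve<t'$ and $t'+2\ve<r-1+1/p$. Take $k>\max\{r+2,\lambda_0+t'\}$.

Let $u,h\in C^\infty(\ov D)$ be harmonic $(0,q)$-forms, $q\ge1$, with $\iota_\rho(u-h)=0$ on $bD$. Put
\[
\Ec=[h]_{t+1}+[\dbar u]_t+\{\dbar\vt u\}_{t-1/2}+\|u\|_1 .
\]
Then
\begin{equation}\label{main1}
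[u]_{t'}+\{\vt u\}_t\lesssim\Ec,\qquad [\vt u]_t\lesssim\Ec+[h]_{t+1+\ve}.
\end{equation}
If $p<\infty$ or $q=1$, then $[\vt u]_t\lesssim\Ec$.
\end{prop}

\begin{proof}
For each $\alpha$ with $|\alpha|=k$, apply Lemma \ref{L:dec} to $U=u-h$, and put $\Gamma'=\Gamma+\pa^\alpha h$. Then
\begin{equation}\label{two}
\pa^\alpha u=T+(\Gamma'-\vt\Sigma),\qquad \pa^\alpha\vt u=\vt T+\vt\Gamma' .
\end{equation}
Note that $\Sigma$ has disappeared from the second identity. Put $\Ec'=\Ec+[u]_{t+3\ve}$, so that $[U]_{t+3\ve}\lesssim\Ec'$. By \eqref{Gam} with $\sigma=t$,
\begin{equation}\label{Gp}
\|\delta^{k-t-1}\Gamma'\|_p+\|\delta^{k-t}\nabla\Gamma'\|_p\lesssim\Ec' .
\end{equation}

The form $\vt T$ is tangential and $\vt$-closed. Apply \eqref{A1} to the second identity in \eqref{two}, with $\lambda=k-t$. We get
\begin{equation}\label{first}
\|\delta^{k-t}\pa^\alpha\vt u\|_X+\|\delta^{k-t}\vt T\|_X\lesssim\Ec' .
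\end{equation}

Next apply \eqref{A2} to the first identity in \eqref{two}, with $\lambda=k-t'$. Since $\lambda+\frac12\ge k-t$, we have $M\lesssim\Ec'$ by \eqref{first}. By \eqref{Gp}, and by \eqref{Sig} with $\sigma=t'$,
\[
\|\delta^{k-t'-\ve}(\Gamma'-\vt\Sigma)\|_p\lesssim\Ec'+[U]_{t'-1+2\ve}\lesssim\Ec' .
\]
Summing over $\alpha$ and using Lemma \ref{L:norm}(c), we obtain $[u]_{t'}\lesssim\Ec+[u]_{t+3\ve}$. All these norms are finite, so Lemma \ref{L:norm}(c) lets us absorb the last term. Hence $\Ec'\lesssim\Ec$, and the first estimate in \eqref{main1} follows.

By \eqref{Gam} with $\sigma=t+\ve$, we have $\|\delta^{k-t-\ve}\nabla\Gamma'\|_p\lesssim\Ec+[h]_{t+1+\ve}$. Applying \eqref{A2} to the second identity in \eqref{two} gives the second estimate in \eqref{main1}. If $p<\infty$, then $X=L^p$ and \eqref{first} already gives $[\vt u]_t\lesssim\Ec$. If $q=1$, then $\vt u$ is a function, and we use the last assertion of Proposition \ref{P:tan} together with \eqref{Gp}.
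\end{proof}

\subsection{Proof of the theorems}
Let $s\ge0$. Let $f$ be a smooth $(0,q)$-form, $0\le q\le n$, compactly supported in a fixed ball containing $\ov D$. Write $\|f\|$ for $\|f\|_{(s)}$, except that $\|f\|$ is the supremum norm if $p=\infty$ and $s=0$. Cutting off the Newtonian potential of $f$, we obtain $\beta\in C_c^\infty(\C^n)$ with
\[
\Box\beta=f\ \text{ near }\ov D,\qquad \|\beta\|_{(s+2)}\lesssim\|f\| .
\]
Define
\[
u_1=\dbar\beta-S_{q+1}^*f,\qquad u_0=\beta-N_qf,
\]
where $u_0$ is defined only for $q\ge1$, and $u_1=0$ for $q=n$. By \eqref{NS},
\begin{equation}\label{ops}
S_{q+1}^*f=\dbar\beta-u_1,\qquad \Pc_qf=\dbar\vt\beta+\vt u_1,\qquad S_qf=\vt\beta-\vt u_0 .
\end{equation}
Thus $\dbar u_1=0$ and $\dbar\vt u_1=0$, so $u_1$ is harmonic. The form $u_0$ is also harmonic, and
\begin{equation}\label{link}
\dbar u_0=u_1,\qquad \dbar\vt u_0=-\vt u_1 .
\end{equation}
The terms in \eqref{ops} that involve $\beta$ satisfy the desired estimates. It remains to treat $u_1$, $\vt u_1$ and $\vt u_0$.

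\smallskip
\emph{Step 1: $p\ge2$.} The $L^2$ theory gives
\begin{equation}\label{low}
\|u_0\|_1+\|u_1\|_1\lesssim\|f\| .
\end{equation}
We shall use Proposition \ref{P:main} twice, with the same $\ve$, $\ell$ and $k$.

Let $s<r-1+1/p$. Take $u=u_1$, $h=H(\dbar\beta)$ and $t=s$. The boundary condition holds because $S_{q+1}^*f\in\dom\dbar^*$. By Lemma \ref{L:dir}(b) and \eqref{low}, $\Ec\lesssim\|f\|$. Hence
\begin{equation}\label{e1}
\{\vt u_1\}_s\lesssim\|f\|,\qquad\text{and}\qquad [\vt u_1]_s\lesssim\|f\|\ \text{ if }p<\infty\text{ or }q=0 .
\end{equation}

Suppose now that $s+\frac12<r-1+1/p$. Then we may take $t'=s+\frac12$, and we get
\begin{equation}\label{e2}
[u_1]_{s+1/2}\lesssim\|f\| .
\end{equation}
Next take $u=u_0$, $h=H\beta$ and $t=s+\frac12$, with $t'$ slightly larger than $t$. By Lemma \ref{L:dir}(b), $[h]_{t+1+\ve}\lesssim\|f\|$. By \eqref{link}--\eqref{e2}, $\Ec\lesssim\|f\|$. Therefore
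\begin{equation}\label{e3}
[\vt u_0]_{s+1/2}\lesssim\|f\| .
\end{equation}

\smallskip
\emph{Step 2: $p<2$.} Apply Step 1 with $s=0$ and the conjugate exponent $p'$. By \eqref{ops} and Lemma \ref{L:norm}(a), all the operators $S_q$ and $S_q^*$ are bounded on $L^{p'}(D)$, uniformly in $\nu$. By duality they are bounded on $L^p(D)$, and by \eqref{NS} so is $N_q$. This proves \eqref{low}. The rest of Step 1 applies without change.

\smallskip
\emph{Step 3: the limit.} We now restore the index $\nu$, and let $D$ be the original domain. By Lemma \ref{L:lim} and \eqref{ops}, the harmonic forms $u_1$, $\vt u_1$ and $\vt u_0$ of $D_\nu$ converge weakly to the corresponding forms of $D$. Hence they converge locally uniformly, with all derivatives. By Fatou's lemma, the bounds on $[\vt u_1]_s$, $[u_1]_{s+1/2}$ and $[\vt u_0]_{s+1/2}$ in \eqref{e1}--\eqref{e3} hold on $D$. Lemma \ref{L:JK} and \eqref{ops} give the asserted estimates for $\Pc_q$, $S_q$ and $S_q^*$ on smooth data. Note that $s=0$ is admissible in \eqref{e2} and \eqref{e3} even for $p=\infty$, since $r\ge2$.

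For $p<\infty$, smooth forms are dense. For $p=\infty$, extend $f$ to $\C^n$ and mollify it. The approximants converge in $L^2$ with bounded norms, and H\"older--Zygmund bounds pass to the limit. Finally, the estimates for $N_q$ follow from the last identity in \eqref{NS}, by applying the half-derivative gain twice. This proves Theorems \ref{T1} and \ref{T2}. \qed

\section{Proof of Theorem \ref{T3}}

Put $x_1=\operatorname{Re}z_1$, and let
\[
w(x)=\sum_{j\ge1}j^{-2}2^{-jr}\cos(2^jx),\qquad \rho=|z|^2-1+\eta\,w(x_1).
\]
Then $w\in C^r$. For small $\eta>0$ the domain $D=\{\rho<0\}$ is strictly convex with $C^r$ boundary.

Let $\chi$ be any nonzero test function. For large $j$, the Littlewood--Paley piece of $\chi w'$ at frequency $2^j$ has $L^p$ norm $\gtrsim j^{-2}2^{-j(r-1)}$. So if $\mu>r-1$ and $1<p\le\infty$, then $w'(x_1)$ is not locally in the Besov space $B^\mu_{p,p}$ on any open set.

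Let $V\in C(\ov D)\cap\dom\dbar^*$ be a $(0,q)$-form. Suppose that $V\in H^{\sigma,p}(D)$, or $V\in\Lambda^\sigma(\ov D)$ if $p=\infty$, with $\sigma>r-1+1/p$. We claim that
\begin{equation}\label{van}
\iota_1V=0\quad\text{on }bD .
\end{equation}
We may assume that $\sigma<r$. On the dense open part of $bD$ where $\operatorname{Im}z_n\ne0$, the boundary is a $C^r$ graph and $x_1$ is one of its coordinates. There the trace of $V$ is locally in $B^\mu_{p,p}$, where $\mu=\sigma-1/p>r-1$. The boundary condition $\iota_\rho V=0$ reads
\[
\Big(\ov z_1+\frac\eta2w'(x_1)\Big)\iota_1V=-\sum_{j\ge2}\ov z_j\,\iota_jV .
\]
The continuous functions in $B^\mu_{p,p}$ form an algebra, in which nonvanishing elements are locally invertible. So if a coefficient of $\iota_1V$ were nonzero at some point, $w'(x_1)$ would be in $B^\mu_{p,p}$ nearby. This proves \eqref{van}.

It now suffices to find smooth data whose images violate \eqref{van}. Let $1\le q\le n-1$ and $\xi=d\ov z_1\wedge\dots\wedge d\ov z_{q+1}$. Put
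\[
V_0=\iota_\rho\xi=-\dbar^*(\rho\xi)\in C^1(\ov D).
\]
Then $\Pc_qV_0=0$ and $V_0=S_{q+1}\dbar V_0$. Moreover
\[
\iota_1V_0=-\iota_\rho(d\ov z_2\wedge\dots\wedge d\ov z_{q+1})
\]
does not vanish identically on $bD$.

Fix $m>4n$. Choose $f_j\in C^\infty(\ov D)$ with $f_j\to V_0$ in $H^{1,m}(D)$, and $\phi_j\in C_c^\infty(D)$ with $\phi_j\to\dbar V_0$ in $L^m(D)$. By Theorem \ref{T1} and Sobolev's embedding, the forms
\[
f_j-\Pc_qf_j\qquad\text{and}\qquad S_{q+1}\phi_j=N_q\vt\phi_j
\]
are continuous on $\ov D$ and converge uniformly to $V_0$. They belong to $\dom\dbar^*$, and for large $j$ they violate \eqref{van}. So they lie in none of the spaces listed in Theorem \ref{T3}. \qed

\begin{thebibliography}{BGS87}

\bibitem[AS79]{AS79} P. Ahern and R. Schneider, \emph{Holomorphic Lipschitz functions in pseudoconvex domains}, Amer. J. Math. \textbf{101} (1979), 543--565.

\bibitem[Ali89]{Ali89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989), 173--230.

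\bibitem[BGS87]{BGS87} R. Beals, P. Greiner and N. Stanton, \emph{$L^p$ and Lipschitz estimates for the $\dbar$-equation and the $\dbar$-Neumann problem}, Math. Ann. \textbf{277} (1987), 185--196.

\bibitem[BC00]{BC00} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem[Cha89]{Cha89} D.-C. Chang, \emph{Optimal $L^p$ and H\"older estimates for the Kohn solution of the $\dbar$-equation on strongly pseudoconvex domains}, Trans. Amer. Math. Soc. \textbf{315} (1989), 273--304.

\bibitem[CS01]{CS01} S.-C. Chen and M.-C. Shaw, \emph{Partial differential equations in several complex variables}, AMS/IP, 2001.

\bibitem[Chr91]{Chr91} M. Christ, \emph{On the $\dbar$ equation in weighted $L^2$ norms in $\C^1$}, J. Geom. Anal. \textbf{1} (1991), 193--230.

\bibitem[CT73]{CT73} J.-M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

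\bibitem[Dem82]{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem[DF83]{DF83} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

\bibitem[GT01]{GT01} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gon19]{Gon19} X. Gong, \emph{H\"older estimates for homotopy operators on strictly pseudoconvex domains with $C^2$ boundary}, Math. Ann. \textbf{374} (2019), 841--880.

\bibitem[GS77]{GS77} P. Greiner and E. M. Stein, \emph{Estimates for the $\dbar$-Neumann problem}, Princeton University Press, 1977.

\bibitem[HR71]{HR71} G. M. Henkin and A. V. Romanov, \emph{Exact H\"older estimates of the solutions of the $\dbar$-equation}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 1171--1183.

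\bibitem[JK95]{JK95} D. Jerison and C. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995), 161--219.

\bibitem[Koh63]{Koh63} J. J. Kohn, \emph{Harmonic integrals on strongly pseudo-convex manifolds I, II}, Ann. of Math. \textbf{78} (1963), 112--148; \textbf{79} (1964), 450--472.

\bibitem[LS12]{LS12} L. Lanzani and E. M. Stein, \emph{The Bergman projection in $L^p$ for domains with minimal smoothness}, Illinois J. Math. \textbf{56} (2012), 127--154.

\bibitem[LR86]{LR86} I. Lieb and R. M. Range, \emph{Integral representations and estimates in the theory of the $\dbar$-Neumann problem}, Ann. of Math. \textbf{123} (1986), 265--301.

\bibitem[Lig84]{Lig84} E. Ligocka, \emph{The H\"older continuity of the Bergman projection and proper holomorphic mappings}, Studia Math. \textbf{80} (1984), 89--107.

\bibitem[MS98]{MS98} J. Michel and M.-C. Shaw, \emph{Subelliptic estimates for the $\dbar$-Neumann operator on piecewise smooth strictly pseudoconvex domains}, Duke Math. J. \textbf{93} (1998), 115--128.

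\bibitem[PS77]{PS77} D. H. Phong and E. M. Stein, \emph{Estimates for the Bergman and Szeg\"o projections on strongly pseudo-convex domains}, Duke Math. J. \textbf{44} (1977), 695--704.

\bibitem[Shi22]{Shi22} Z. Shi, \emph{Boundary regularity of the Bergman kernel in H\"older space}, arXiv:2207.06292.

\bibitem[SY21]{SY21} Z. Shi and L. Yao, \emph{Sobolev $\frac12$ estimates for $\dbar$ equations on strictly pseudoconvex domains with $C^2$ boundary}, arXiv:2107.08913.

\bibitem[Str10]{Str10} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev theory of the $\dbar$-Neumann problem}, European Mathematical Society, 2010.

\bibitem[Tri83]{Tri83} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.

\end{thebibliography}

\end{document}
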